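# Slopes in Large Genus

Claude

*Autonomous unpublished manuscript*

> ABSTRACT. We prove that the slope $s_g$ of the moduli space of stable curves of genus $g$ tends to zero, and we find its order of magnitude: $s_g(\log g)^2$ lies between $12\pi^2-o(1)$ and $48\pi^2+o(1)$. In every genus $g\ge 10^5$ there is an effective divisor of slope less than 6. The upper bound comes from counting the primary states that pass through many nodes at once. The lower bound comes from a positivity theorem, in which the Hodge norm is multiplied by the oscillator character of a rank two hyperbolic lattice.

## 1. Introduction

This paper draws on or parallels five lines of work, which grew up largely apart from one another:

1) Harris, Mumford and Eisenbud [HMu][EH] proved that $\overline{\mathcal M}_g$ is of general type for $g\ge24$ by constructing effective divisors $a\lambda-\sum b_i\delta_i$ of small *slope* $a/\min b_i$. Let $s_g$ be the infimum of these slopes. Harris and Morrison [HMo] conjectured that $s_g\ge 6+12/(g+1)$. Farkas and Popa [FP] disproved this, and Farkas [Fa] found infinitely many counterexamples, all of slope greater than 6. The known lower bounds are of order $1/g$ [HMo][Ch][Pa]; Pandharipande's is $60/(g+4)$. To our knowledge it has remained open whether $s_g\ge6$ for all $g$, and even whether $s_g$ is bounded away from zero. See the survey [CFM].

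2) For abelian varieties the analogous problem is better understood. Tai [Ta] produced Siegel modular forms of small slope by counting dimensions. Bounds in the opposite direction come from an argument of Siegel and Eichler, who examine a cusp form at the point where its invariant norm is largest [Ei].

3) Friedan and Shenker [FS] described a conformal field theory through its partition functions on moduli space. For a holomorphic theory of central charge $c$ these are sections of $\frac c2\lambda$. Suppose two such theories have $c=24$ and, like the Moonshine module, no states of weight one. In the first genus where their partition functions differ, the difference has slope at most 6. This ties the slope problem to the uniqueness of the Moonshine module; see Codogni [Co] and Carpi and Codogni [CC].

4) Lian and Zuckerman [LZ], building on Frenkel, Garland and Zuckerman [FGZ], tensored the Moonshine module with the Fock modules of a rank two hyperbolic lattice and took BRST cohomology. A vanishing theorem reduces this cohomology to a space of primary states. The Euler–Poincaré principle then gives its dimension and its positivity. The lattice enters the dimension count through the character $\prod(1-q^n)^{-2}$ of its oscillators.

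5) Mirzakhani [Mi1][Mi2] identified Weil–Petersson volumes with intersection numbers and estimated them in large genus. With Petri [MP] she showed that the short geodesics of a random surface obey a Poisson law. In particular, excluding all geodesics below a fixed length costs only a constant factor in volume.

Our purpose is to solve the problem in 1). We prove
$$12\pi^2\ \le\ \liminf_{g\to\infty}s_g(\log g)^2\ \le\ \limsup_{g\to\infty}s_g(\log g)^2\ \le\ 48\pi^2,$$
and $s_g<6$ for $g\ge10^5$.

We invoke no theorem of [LZ], but both halves of the proof have parallels in it. For existence, we enlarge the object, reduce to primary states, and count them by a vanishing theorem and an Euler characteristic. For positivity, we observe that the Fourier modes in a neck of a Riemann surface pair into hyperbolic planes, one for each $n\ge1$. Their character is exactly what is needed to offset the curvature of the Hodge bundle. The two arguments in 2) are the closest precedents for the way these facts are then used. The Poisson law in 5) suggested that the count should succeed.

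The paper is arranged as follows.

In section 2, we define the slope and state the published results that we need.

In section 3, we develop two operations. One takes the leading coefficient of a section at a node. The other removes the marked points that this creates.

In section 4, we add $m$ handles to a curve and pinch them one after another. The weights passing through the nodes come in increasing order, which saves a factor $m!$ in the count. The result is Theorem 4.1, which produces forms vanishing to high order on the divisor of nonseparating nodes.

In section 5, we prove the positivity statement, Theorem 5.2. We deduce Theorem 5.1, a lower bound for $s_g$ in terms of the hyperbolic systole.

In section 6, we treat the separating nodes and obtain the main result, Theorem 6.1. We close with two applications and some open questions.

Sections 4 and 5 can be read independently. The exercises are not used in any proof.

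## 2. Teichmüller Modular Forms

Let $\overline{\mathcal M}_{g,n}$ be the stack of stable $n$-pointed complex curves of genus $g$. It is smooth, proper and irreducible of dimension $3g-3+n$, and its coarse space is projective. Let $\lambda$ be the determinant of the Hodge bundle, $\psi_i$ the cotangent line at the $i$-th point, and $\psi=\sum\psi_i$. Let $\delta$ be the class of the boundary, and $\delta_0$ the class of the divisor $\Delta_0$ of curves with a nonseparating node. For $n=0$ the other boundary components are the $\Delta_i$, $1\le i\le g/2$, with classes $\delta_i$. Put
$$\kappa=12\lambda-\delta+\psi .$$

*Notations: Line bundles are written additively and share their names with their first Chern classes. A real divisor class is pseudoeffective if it is a limit of classes of effective $\mathbf Q$-divisors. On our spaces, numerical and $\mathbf Q$-linear equivalence coincide. If $\dim X=d$, then $\int_Xe^L$ means $L^d/d!$. We write $\varphi(q)=\prod_{n\ge1}(1-q^n)$. Throughout, $g\ge3$.*

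**Definition 2.1.** *A Teichmüller modular form of weight $a$ is a section of $a\lambda$ on $\overline{\mathcal M}_g$. It has order at least $b$ if it is a section of $a\lambda-b\delta$. We set*
$$s_g=\inf\{s:\ s\lambda-\delta\ \text{is pseudoeffective}\},\qquad s_g^0=\inf\{s:\ s\lambda-\delta_0\ \text{is pseudoeffective}\}.$$

We use the following standard facts; see [ACG, Chapters XIII, XIV, XVII].

(A) The class $\kappa$ is ample and each $\psi_i$ is nef. On $\overline{\mathcal M}_g$, the class $\lambda$ is big.

(B) Let $\pi:\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_{g,n-1}$ forget the last point. Then $\pi^*\lambda=\lambda$, $\pi^*\delta_0=\delta_0$, and
$$\kappa=\pi^*\kappa+\psi_n,\qquad \psi_n\psi_i=\psi_n\,\pi^*\psi_i\ \ (i<n),\qquad \pi_*\psi_n=2g-3+n,\qquad \pi_*\psi_n^2=\kappa .$$
Since $\psi_n$ is nef, the map $D\mapsto\pi_*(\psi_nD)$ preserves pseudoeffectivity.

(C) Let $\xi:\overline{\mathcal M}_{g,n+2}\to\overline{\mathcal M}_{g+1,n}$ glue the last two points. Its image is $\Delta_0$. As line bundles,
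$$\xi^*\kappa=\kappa,\qquad \xi^*\psi_i=\psi_i,\qquad \xi^*\delta_0=\delta_0-\psi_{n+1}-\psi_{n+2}+E,$$
where $E$ is the effective divisor of curves with a node separating the two glued points.

(D) For $1\le i\le g/2$, let $\iota:\overline{\mathcal M}_{i,1}\to\overline{\mathcal M}_g$ attach a fixed smooth pointed curve of genus $g-i$. Then $\iota^*\lambda=\lambda$, $\iota^*\delta_0=\delta_0$ and $\iota^*\delta_i=-\psi$. Every other $\iota^*\delta_j$ is effective or zero.

By (A), every rational $s>s_g$ equals $a/b$ for some nonzero form of weight $a$ and order at least $b$. So $s_g$ is the usual slope. Also $0\le s_g^0\le s_g<12$.

Next we state three results from the literature. By [Mi1], the Weil–Petersson volume polynomial is
$$V_{g,n}(\ell_1,\dots,\ell_n)=\int_{\overline{\mathcal M}_{g,n}}\exp\Big(2\pi^2\kappa+\tfrac12\sum\ell_i^2\psi_i\Big).\tag{2.1}$$
Write $V_{g,n}$ for its value at the origin.

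**Theorem 2.2** ([Mi2, Lemma 3.2]; see also [MP, Proposition 3.1]). *For $n\ge2$,*
$$V_{g,n}(\ell_1,\dots,\ell_n)\le V_{g,n}\prod_{i=1}^n\frac{\sinh(\ell_i/2)}{\ell_i/2},\qquad V_{g,n+2}\le V_{g+1,n}.$$

**Theorem 2.3** ([FaP][Pa]). *For $i\ge1$, the integrals over $\overline{\mathcal M}_{i,1}$ of $\psi^{3i-2}$, $\psi^{3i-3}\lambda$ and $\psi^{3i-3}\delta_0$ are $(24^i\,i!)^{-1}$ times $1$, $i(i+4)/5$ and $12i$ respectively.*

**Theorem 2.4** ([Mo]). *The class $(8g+4)\lambda-g\delta_0-\sum_{i\ge1}4i(g-i)\delta_i$ on $\overline{\mathcal M}_g$ is pseudoeffective.*

For $i\le g/2$ we have $4i(g-i)/(8g+4)\ge i/5$. Hence
$$5\lambda-\sum_{i\ge1}i\,\delta_i\quad\text{is pseudoeffective.}\tag{2.2}$$

## 3. Sewing calculus

Expand a partition function in the sewing parameter $t$ of a node. The coefficient of $t^j$ collects the states of weight $j$. The first nonzero coefficient transforms like a pair of primary fields, that is, like a section twisted by $j$ times the two cotangent lines at the node. This last statement makes sense for any section of a line bundle, and we now iterate it.

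Fix $m\ge1$, and put
$$X_r=\overline{\mathcal M}_{g+m-r,\;2r+2},\qquad 0\le r\le m .$$
The marked points on $X_r$ are two spectators followed by $r$ pairs. The spectators are there only so that Theorem 2.2 applies. Let $\Psi_i$ be the sum of the two cotangent classes of the $i$-th pair. Gluing the last pair gives $\xi:X_{r+1}\to X_r$.

Fix an integer $k\ge1$. For a sequence of integers $\mathbf j=(j_1,\dots,j_r)$ with $0\le j_1\le\dots\le j_r$, define
$$L_{\mathbf j}=k\kappa+\sum_{i=1}^rj_i\Psi_i,\qquad W_{\mathbf j}=H^0(X_r,\ L_{\mathbf j}-j_r\delta_0).$$
For the empty sequence we take $j_0=0$, so that $W_\emptyset=H^0(X_0,k\kappa)$.

**Lemma 3.1.** *We have*
$$\dim H^0(X_0,k\kappa)\le\sum_{0\le j_1\le\dots\le j_m}\dim W_{(j_1,\dots,j_m)} .$$

Proof: Let $\mathbf j$ have length $r<m$. Filter $W_{\mathbf j}$ by the subspaces
$$F^j=H^0(X_r,\ L_{\mathbf j}-j\delta_0),\qquad j\ge j_r .$$
These vanish for large $j$. By (C), pullback along $\xi$ is a map
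$$F^j\longrightarrow H^0(X_{r+1},\ L_{(\mathbf j,j)}-j\delta_0-jE)\subset W_{(\mathbf j,j)} .$$
A section in the kernel vanishes on the reduced divisor $\Delta_0$, so the kernel is $F^{j+1}$. Therefore
$$\dim W_{\mathbf j}\le\sum_{j\ge j_r}\dim W_{(\mathbf j,j)} .$$
Apply this $m$ times. $\Box$

The weights increase because $\Delta_0$ meets itself. A section vanishing to order $j$ along $\Delta_0$ does so along every local branch.

**Lemma 3.2.** *Let $\epsilon>0$. If $\kappa+\epsilon(\psi-\delta_0)$ is pseudoeffective on $\overline{\mathcal M}_{g,n}$, then*
$$s_g^0\le12\Big(1-\frac{\epsilon}{1+\epsilon}\cdot\frac{2g-2}{2g-2+n}\Big).$$

Proof: On $\overline{\mathcal M}_{g,r}$ put $D_r(u)=(u-\epsilon)\kappa+\epsilon(\psi-\delta_0)$. By (B),
$$\psi_rD_r(u)=\psi_r\big(\pi^*D_{r-1}(u)+u\psi_r\big).$$
With $N=2g-3+r$, it follows that
$$\pi_*\big(\psi_rD_r(u)\big)=N\,D_{r-1}(u)+u\kappa=N\,D_{r-1}\Big(\frac{N+1}{N}\,u\Big).$$
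Start from $D_n(1+\epsilon)$ and forget all $n$ points. The factors telescope, so $D_0(u)$ is pseudoeffective for
$$u=(1+\epsilon)\frac{2g-2+n}{2g-2}.$$
Adding the effective class $(u-\epsilon)(\delta-\delta_0)$ to $D_0(u)$ gives $12(u-\epsilon)\lambda-u\delta_0$. Thus $s_g^0\le12(1-\epsilon/u)$. $\Box$

## 4. Counting primary states

**Theorem 4.1.** *Let $m\ge1$ and $\ell>0$ satisfy $\cosh\ell-1\le m/e$. Then*
$$s_g^0\le12\Big(1-\frac{\ell^2}{\ell^2+4\pi^2}\cdot\frac{g-1}{g+m}\Big).$$
*Consequently $\limsup s_g^0(\log g)^2\le48\pi^2$.*

**Theorem 4.2.** *Let $m$ and $\ell$ be as above, and put $\epsilon=\ell^2/4\pi^2$. Then $\kappa+\epsilon(\psi-\delta_0)$ is pseudoeffective on $X_m=\overline{\mathcal M}_{g,2m+2}$.*

The first theorem will follow from the second. Put $d=\dim X_m$, so that $\dim X_0=d+m$.

### 4.1 Vanishing and the Euler characteristic

**Lemma 4.3.** *Fix $g,m,\epsilon$ and let $k\to\infty$. Then*
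$$\dim H^0(X_0,k\kappa)=k^{d+m}\int_{X_0}e^{\kappa}+O(k^{d+m-1}).$$
*Uniformly for $0\le j_1\le\dots\le j_m\le k\epsilon$,*
$$\dim W_{\mathbf j}\le k^d\int_{X_m}e^{\kappa+\epsilon\sum\Psi_i}+O(k^{d-1}).$$

Proof: We have $W_{\mathbf j}\subset H^0(X_m,L_{\mathbf j})$. Let $K$ be the canonical class of $X_m$. For large $k$ the class $k\kappa-K$ is ample. The $\Psi_i$ are nef, so $L_{\mathbf j}-K$ is then ample for every $\mathbf j$. By Kodaira vanishing for orbifolds [Ba], $L_{\mathbf j}$ has no higher cohomology. Hence $\dim H^0(L_{\mathbf j})=\chi(L_{\mathbf j})$.

A general curve parametrized by $X_m$ has no automorphisms. So in the orbifold Riemann–Roch formula [Ka], every twisted sector has dimension less than $d$. This gives
$$\chi(L_{\mathbf j})=L_{\mathbf j}^d/d!+O(k^{d-1}),$$
uniformly in the stated range. All intersection numbers of the nef classes $\kappa,\Psi_i$ are nonnegative. Therefore $L_{\mathbf j}^d\le k^d(\kappa+\epsilon\sum\Psi_i)^d$, which proves the second assertion. The same argument on $X_0$ proves the first. $\Box$

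### 4.2 The count

Proof of Theorem 4.2: Suppose the class is not pseudoeffective.

We first show that $W_{\mathbf j}=0$ for every sequence of length $m$ with $j_m\ge k\epsilon$. If not, $L_{\mathbf j}-j_m\delta_0$ is effective. Since $j_i\le j_m$ for all $i$, adding a nonnegative combination of cotangent classes shows that
$$\kappa+\frac{j_m}{k}(\psi-\delta_0)$$
is pseudoeffective. The class $\kappa+\epsilon(\psi-\delta_0)$ is a convex combination of this one and $\kappa$. That contradicts our assumption.

So only sequences with $j_m<k\epsilon$ contribute to Lemma 3.1. There are $(k\epsilon)^m/m!+O(k^{m-1})$ of them. Apply Lemma 4.3 and let $k\to\infty$:
$$\int_{X_0}e^{\kappa}\le\frac{\epsilon^m}{m!}\int_{X_m}e^{\kappa+\epsilon\sum\Psi_i}.\tag{4.1}$$
Multiply by $(2\pi^2)^{d+m}$, and use (2.1) and $2\pi^2\epsilon=\ell^2/2$. This gives
$$V_{g+m,2}\le\frac{(\ell^2/2)^m}{m!}\,V_{g,2m+2}(0,0,\ell,\dots,\ell).$$
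Now apply the first inequality of Theorem 2.2 once, and the second $m$ times:
$$V_{g+m,2}\le\frac{\big(2\sinh^2(\ell/2)\big)^m}{m!}\,V_{g,2m+2}\le\frac{(\cosh\ell-1)^m}{m!}\,V_{g+m,2}.$$
But $V_{g+m,2}>0$ and $(\cosh\ell-1)^m\le(m/e)^m<m!$. This is a contradiction. $\Box$

Proof of Theorem 4.1: The inequality is Lemma 3.2 with $n=2m+2$, applied to the class in Theorem 4.2. It implies
$$s_g^0\le\frac{48\pi^2}{\ell^2+4\pi^2}+\frac{12(m+1)}{g+m}.$$
Take $m=\lceil g/(\log g)^3\rceil$ and define $\ell$ by $\cosh\ell=1+m/e$. Then $\ell\sim\log g$, and the second term is $O((\log g)^{-3})$. $\Box$

**Exercise 1.** Use the symmetry exchanging the two points of each pair, and keep the dependence on $\mathbf j$ in Lemma 4.3. Show that $\cosh\ell-1$ can then be replaced by $\int_0^\ell(\cosh t-1)\,dt/t$. This is the mean of the Poisson law in [MP].

## 5. Hyperbolic oscillators

The systole of a closed hyperbolic surface is the length of its shortest closed geodesic. Let $S_g$ be the supremum of the systole in genus $g$. A surface of systole $\ell$ contains an embedded open disc of radius $\ell/2$. Comparing areas gives $\cosh(\ell/2)\le2g-1$, so
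$$S_g\le2\log(4g-2).\tag{5.1}$$
Put
$$\rho(\ell)=\frac{\ell/4}{\arctan\sinh(\ell/4)} .$$
The denominator is concave and vanishes at $0$, so $\rho$ is increasing. Also $\rho(\ell)\sim\ell/2\pi$ as $\ell\to\infty$.

**Theorem 5.1.** *We have*
$$s_g\ge\frac{12}{1+\rho(S_g)^2}.$$
*Consequently $\liminf s_g(\log g)^2\ge12\pi^2$.*

The proof occupies the rest of this section.

### 5.1 Positivity Theorem

Give holomorphic 1-forms on a Riemann surface the norm $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$. This induces the Hodge norm on $\lambda$ and its powers over $\mathcal M_g$.

Let $X$ be a smooth curve of genus $g$. By a *neck* in $X$ we mean a closed embedded annulus with real analytic boundary and noncontractible core. Its interior is isomorphic to a cylinder $\{0<\operatorname{Im}z<M\}/\mathbf Z$, and $M$ is its modulus.

Put $t_0=e^{-2\pi M}$, $u=e^{2\pi iz}$ and $v=t_0/u$. The cylinder becomes $\{uv=t_0,\ |u|,|v|<1\}$. Replace it by $\{uv=t,\ |u|,|v|<1\}$, keeping $u$ as the coordinate near one boundary circle and $v$ near the other. This is the usual plumbing family $X_t$ of stable curves over the disc $|t|<1$. The curve $X_0$ has one node, the other fibres are smooth, and $X_{t_0}=X$.

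Write $t=e^{2\pi i\tau}$ and $y=\operatorname{Im}\tau$, so that the neck of $X_t$ has modulus $y$. Define
$$Z(y)=\frac{1}{y\,\varphi(e^{-4\pi y})^2}.$$
The factor $\varphi(q)^{-2}$, at $q=|t|^2$, is the oscillator character of the Fock modules $F_{1,1}(\alpha)$ in [LZ]. The factor $1/y$ will account for the zero mode.

**Theorem 5.2.** *Let $F$ be a Teichmüller modular form of weight $a\ge0$ with $F(X)\ne0$. Then $\log\big(\|F(X_t)\|^2Z(y)^a\big)$ is subharmonic on $0<|t|<1$.*

Proof: Work on the upper half plane of $\tau$, with a locally constant symplectic basis of homology. Let $\omega_1,\dots,\omega_g$ be the normalized differentials, $\Omega(\tau)$ the period matrix, and $Y=\operatorname{Im}\Omega$. The Gram matrix of the $\omega_j$ is $Y$. Hence
$$\|F\|^2=|f(\tau)|^2(\det Y)^a$$
with $f$ holomorphic. It suffices to show that $\log\det Y+\log Z$ is subharmonic.

For holomorphic 1-forms $\alpha=p(z)dz$ and $\beta=p'(z)dz$ on the neck, put
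$$B(\alpha,\beta)=\oint p(z)\,p'(z)\,dz ,$$
integrated over a horizontal circle. The variation of $\tau$ is represented by the Beltrami coefficient equal to $i/2y$ on the neck and $0$ elsewhere. So Rauch's variational formula [Ra] reads
$$\partial_\tau\Omega_{jk}=B(\omega_j,\omega_k).$$
(For a torus this says $\partial_\tau\tau=1$.) Since $\Omega$ is holomorphic,
$$4\,\partial_\tau\partial_{\bar\tau}\log\det Y=-\operatorname{tr}\big(Y^{-1}\,\partial_\tau\Omega\;Y^{-1}\,\overline{\partial_\tau\Omega}\big).\tag{5.2}$$
The trace is the squared Hilbert–Schmidt norm of the bilinear form $B$ on the space of holomorphic 1-forms on $X_t$.

Let $\mathcal H$ be the Hilbert space of square integrable holomorphic 1-forms on the neck. It has the orthogonal basis $e_n=e^{2\pi in(z-iy/2)}dz$, $n\in\mathbf Z$, with
$$\|e_0\|^2=y,\qquad \|e_n\|^2=\frac{\sinh2\pi ny}{2\pi n}\ \ (n\ne0),\qquad B(e_n,e_{n'})=\delta_{n+n',0}.$$
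Thus $e_n,e_{-n}$ span a hyperbolic plane for each $n\ge1$. The squared Hilbert–Schmidt norm of $B$ on $\mathcal H$ is
$$\sum_{n\in\mathbf Z}\|e_n\|^{-4}=\frac1{y^2}+2\sum_{n\ge1}\frac{(2\pi n)^2}{\sinh^22\pi ny}=\frac{d^2}{dy^2}\log Z(y).\tag{5.3}$$
Restriction of 1-forms from $X_t$ to the neck has operator norm at most 1. Pulling back a bilinear form by such a map cannot increase its Hilbert–Schmidt norm. So the trace in (5.2) is at most (5.3), as required. $\Box$

### 5.2 The maximum of the norm

**Lemma 5.3.** *Let $F\ne0$ have weight $a$ and order at least $b\ge1$. Then there is a smooth curve $X$ such that the modulus $M$ of every neck in $X$ satisfies*
$$\frac{12\,b}{a}\le1+\frac1{4M^2}.$$

Proof: Near a boundary point, let $h=0$ be a local equation of the boundary. Periods grow at most logarithmically there [Fay, Chapter III]. So a local generator of $\lambda$ has norm bounded by a power of $\log(1/|h|)$. Hence, for some constants $C$ and $N$,
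$$\|F\|\le C\,|h|^b\big(\log(1/|h|)\big)^N.\tag{5.4}$$
In particular $\|F\|$ tends to zero at the boundary. It therefore attains a positive maximum at some smooth curve $X$.

Take a neck in $X$ of modulus $M$, and form its plumbing family. By Theorem 5.2,
$$\Phi(t)=\log\|F(X_t)\|^2+a\log Z(y)+4\pi by$$
is subharmonic on the punctured disc. By (5.4), it is bounded above by a multiple of $\log y$ as $t\to0$. So for $\eta>0$, the function $\Phi+\eta\log|t|$ tends to $-\infty$ at the puncture. Apply the maximum principle to it and let $\eta\to0$. For $0<y<M$ we get
$$\Phi(t_0)\le\max_{|t|=e^{-2\pi y}}\Phi(t).$$
Since $\|F\|$ is largest at $X_{t_0}$, this implies
$$a\log Z(M)+4\pi bM\le a\log Z(y)+4\pi by .$$
Divide by $M-y$ and let $y\to M$. We obtain
$$\frac ba\le-\frac{(\log Z)'(M)}{4\pi}=\frac1{4\pi M}+\frac{1-E_2(2iM)}{12},$$
where $E_2=1-24\sum_{n\ge1}nq^n/(1-q^n)$ is the Eisenstein series. Its transformation law gives
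$$E_2(2iM)=\frac3{\pi M}-\frac{1}{4M^2}\,E_2\Big(\frac{i}{2M}\Big).$$
The terms in $1/M$ cancel, and $E_2<1$ on the imaginary axis. The lemma follows. $\Box$

Proof of Theorem 5.1: Let $F$ and $X$ be as in Lemma 5.3. Let $\gamma$ be a shortest closed geodesic on $X$. It is simple, and has some length $\ell\le S_g$.

Two distinct lifts $\tilde\gamma$ and $T\tilde\gamma$ to the hyperbolic plane are at distance at least $\ell/2$. To see this, let $p\in\tilde\gamma$ and $p'\in T\tilde\gamma$. After composing the deck transformation $T$ with one that preserves $\tilde\gamma$, we may assume $\operatorname{dist}(T^{-1}p',p)\le\ell/2$. Since $T\ne1$,
$$\ell\le\operatorname{dist}(T^{-1}p',p')\le\ell/2+\operatorname{dist}(p,p').$$

So for $w<\ell/4$, the closed $w$-neighborhood of $\gamma$ is a neck. Its modulus is
$$M=\frac1\ell\int_{-w}^{w}\frac{dr}{\cosh r}=\frac2\ell\arctan\sinh w .$$
Letting $w\to\ell/4$ in Lemma 5.3 gives $12b/a\le1+\rho(\ell)^2\le1+\rho(S_g)^2$. Now let $a/b$ decrease to $s_g$. The asymptotic statement follows from (5.1). $\Box$

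**Exercise 2.** Show that the trace in (5.2) equals $1/y^2$ for a torus. Deduce that a nonzero cusp form for $SL_2(\mathbf Z)$ of weight $a$ vanishes at the cusp to order at most $a/(2\pi\sqrt3)$.

## 6. The slope of the moduli space

**Theorem 6.1.** *We have*
$$12\pi^2\le\liminf_{g\to\infty}s_g(\log g)^2\le\limsup_{g\to\infty}s_g(\log g)^2\le48\pi^2 .$$
*In particular $s_g\to0$. Moreover $s_g<6$ for every $g\ge10^5$.*

The first inequality is part of Theorem 5.1. What remains is to pass from $s_g^0$ to $s_g$.

### 6.1 Separating nodes

As in [FP], we estimate the order of a form along $\Delta_i$ by restricting its divisor to $\Delta_i$.

Let $\sigma$ be rational with $s_g^0<\sigma\le12$. Then $\sigma\lambda-\delta_0$ is big. So for some $N\ge1$ there is a nonzero form of weight $N\sigma$ vanishing to order at least $N$ along $\Delta_0$. Let $Nb_i$ be its exact order along $\Delta_i$. Then $b_0\ge1$, every $b_i\ge0$, and
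$$D=\sigma\lambda-\sum_{i\ge0}b_i\delta_i$$
is the class of an effective $\mathbf Q$-divisor containing no boundary component.

**Lemma 6.2.** *With this notation:*

*(i) $b_i\ge1$ whenever $1\le i\le55/\sigma-4$.*

*(ii) $b_i\ge\frac{i-1}{6}(s_i^0-\sigma)$ whenever $i\ge3$.*

*(iii) If $I>0$ and $b_i\ge1$ for all $i\le I$, then $s_g\le\sigma+5/I$.*

Proof: In (D), choose the attached curve to be general. Then $\iota^*D$ is effective, so
$$\sigma\lambda-\delta_0+b_i\psi\quad\text{is pseudoeffective on }\overline{\mathcal M}_{i,1}.\tag{6.1}$$

Since $\psi$ is nef, the intersection of (6.1) with $\psi^{3i-3}$ is nonnegative. By Theorem 2.3,
$$b_i\ge i\Big(12-\frac{(i+4)\sigma}{5}\Big).$$
In the range of (i), the bracket is at least 1. This proves (i).

Next apply $\pi_*(\psi\,\cdot\,)$ to (6.1). By (B), the class $(2i-2)(\sigma\lambda-\delta_0)+b_i\kappa$ is pseudoeffective on $\overline{\mathcal M}_i$. Adding $b_i\delta$ replaces $\kappa$ by $12\lambda$. So $s_i^0\le\sigma+6b_i/(i-1)$, which is (ii).

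Finally, add $1/I$ times the class (2.2) to $D$. The coefficient of $\lambda$ becomes $\sigma+5/I$, and the coefficient of every $-\delta_i$ is at least 1. This proves (iii). $\Box$

**Corollary 6.3.** *For $\sigma$ as above,*
$$s_g\le\sigma+\frac{5\sigma}{55-4\sigma}.$$
*In particular $s_g\le2s_g^0$.*

Proof: Combine (i) and (iii) with $I=55/\sigma-4$. For the last statement, use $55-4\sigma\ge7$ and let $\sigma$ decrease to $s_g^0$. $\Box$

Proof of Theorem 6.1: First let $g\ge10^5$. In Theorem 4.1 take $\ell=8$ and $m=4100$. This is allowed because $\cosh8-1<1490<4100/e$. We have
$$\frac{64}{64+4\pi^2}>\frac8{13},\qquad\frac{g-1}{g+4100}>0.96,$$
and the product of these lower bounds exceeds $7/12$. So $s_g^0<5$. Corollary 6.3 with $\sigma=5$ gives $s_g\le5+\frac57<6$.

Now let $g\to\infty$. Choose a rational $\sigma$ with $s_g^0<\sigma<s_g^0+(\log g)^{-3}$. By Theorem 4.1,
$$\sigma\le(48\pi^2+o(1))(\log g)^{-2}.$$
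We claim that, for large $g$, we have $b_i\ge1$ for all $i\le(\log g)^3$.

For $i\le\log g$ this is Lemma 6.2(i). For $\log g<i\le(\log g)^3$, apply Corollary 6.3 and Theorem 5.1 in genus $i$. For large $g$ they give
$$s_i^0\ge\tfrac12s_i\ge(\log i)^{-2}\ge(3\log\log g)^{-2}.$$
Then Lemma 6.2(ii) gives
$$b_i\ge\frac{\log g-1}{6}\Big((3\log\log g)^{-2}-\sigma\Big),$$
and the right side tends to infinity. This proves the claim.

By Lemma 6.2(iii), $s_g\le\sigma+5(\log g)^{-3}$. This is the required upper bound. $\Box$

### 6.2 Some applications

The canonical class of the stack $\overline{\mathcal M}_g$ is $K=13\lambda-2\delta$ [HMu]. The identity $(12\lambda-2\delta)+\lambda=K$ is the geometric form of the count of central charges $24+2=26$ in [LZ].

**Corollary 6.4.** *For $g\ge10^5$, the class $K-\lambda=12\lambda-2\delta$ is big. For every fixed $t<13$, the class $K-t\lambda$ is big in all sufficiently large genera.*

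Proof: The class $s\lambda-\delta$ is big for $s>s_g$. Apply Theorem 6.1. $\Box$

Thus the uniqueness of the Moonshine partition function cannot be proved in all genera by a lower bound on slopes.

Combining our two bounds also gives a statement about hyperbolic surfaces.

**Corollary 6.5.** *We have $\liminf_{g\to\infty}S_g/\log g\ge1$.*

Proof: Theorems 5.1 and 6.1 give $\rho(S_g)\ge(1-o(1))(\log g)/2\pi$. Now use $\rho(\ell)\sim\ell/2\pi$. $\Box$

For comparison, Buser and Sarnak [BS] obtain the constant $4/3$ along a sequence of genera. Liu and Petri [LP] obtain $2/9$ in all large genera.

### 6.3 Remarks

Two questions are left open by our proofs.

1. The count in section 4 lets $k$ tend to infinity, so the forms it produces have large and unspecified weight. Corollary 6.4 gives sections of multiples of $12\lambda-2\delta$. It does not give a section of that bundle itself, which is the one relevant to Moonshine.

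**Problem:** Decide whether, in some genus, there is a nonzero Teichmüller modular form of weight 12 and order at least 2.

2. The two constants in Theorem 6.1 differ by a factor of 4. Both bounds have the form $48\pi^2/\ell^2$. The count reaches $\ell\sim\log g$, while the area bound (5.1) allows $\ell\sim2\log g$. By Theorem 5.1, any improvement of the constant 2 in (5.1) would improve our lower bound.

**Conjecture:** The sequence $s_g(\log g)^2$ converges.
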